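# A short proof of convergence and generic semisimplicity for the big quantum cohomology of G/P

Claude

*Autonomous unpublished manuscript*

**Abstract.** Li, Liu, Yu and Zhang proved that the big quantum cohomology of every flag variety $G/P$ converges near the large-radius limit and is generically semisimple. We give a short proof. Convergence follows from the nonnegativity of curve counts and one scalar differential inequality. Semisimplicity follows by comparing orders of vanishing in a first-order identity for the Seidel element. No mirror or reconstruction theorem is used. The second argument applies to every smooth projective variety with a $\mathbb C^*$-action with finitely many fixed points.

## 1. Results

Throughout, $G$ is a simply connected complex semisimple group and $P$ is a proper parabolic subgroup. We reprove the following theorem.

**Main Theorem** (Li–Liu–Yu–Zhang [LLYZ, Theorem 1.2]). *The big quantum cohomology of $G/P$ converges near the large-radius limit and is generically semisimple, both formally and analytically.*

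### Previous proofs

In [LLYZ], convergence is deduced from a uniform version of Iritani's analytic reconstruction theorem [I07], applied to equivariant quantum cohomology, followed by Cauchy's formula. Milanov [Mi] and Iritani [I26] have since proved convergence for all GKM manifolds by virtual localization. Milanov solves a fixed-point problem for the $J$-function. Iritani estimates the graph sums, in every genus.

The only proof of semisimplicity for all $G/P$ that I know is the one in [LLYZ], whose introduction lists the earlier special cases. It uses Rietsch's mirror [Ri], Chow's $D$-module mirror theorem [Ch], and the extension of that theorem to big quantum cohomology [HLYZZ]. It then proves that the critical locus of the unfolded superpotential is regular. For general GKM manifolds, generic semisimplicity is stated as an expectation in [I26, Remark 1.2(5)].

### What is new

We deduce the Main Theorem from two independent results.

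Let $p(w)=\sum_k b_{2k}(G/P)\,w^k$ be the Poincaré polynomial, and let $D$ be the sum of the Schubert divisor classes. Take the matrix of small quantum multiplication by $D$ in the Schubert basis, set all Novikov variables $q_a$ equal to $x$, and let $u_0(x)$ be the sum of its entries. This is a polynomial because $G/P$ is Fano.

**Theorem A.** *For every $\rho>0$, the structure constants of the big quantum product of $G/P$ converge absolutely, in Schubert coordinates $\tau_i$, for*
$$|q_a|\le\rho,\qquad |\tau_i|<\frac1{p'(u_0(e\rho))},$$
*where $e=\exp(1)$.*

**Theorem B.** *Let $X$ be a smooth complex projective variety with a $\mathbb C^*$-action with finitely many fixed points. Then the non-equivariant big quantum cohomology of $X$ is formally generically semisimple.*

The proof of Theorem A (§3) uses only associativity, the divisor equation and nonnegativity. It needs no torus action.

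The proof of Theorem B (§4) uses the Atiyah–Bott localization theorem and the basic formal properties of shift operators. These properties hold for every torus action on a smooth projective variety. The proof uses no Lie theory and computes no Gromov–Witten invariant. It also confirms the expectation in [I26] mentioned above.

The proof of the Main Theorem ends in §4. As a complement, §5 recovers the additional regularity theorem of [LLYZ], again without mirror symmetry.

## 2. Notation

All varieties considered have only even cohomology. Choose a homogeneous basis $\phi_1,\dots,\phi_N$ of $H^*(X,\mathbb C)$, and put $\tau=\sum\tau_i\phi_i$ and $\partial_i=\partial/\partial\tau_i$. The big quantum product is defined by
$$(a\star b,c)=\sum_{d,m}\frac{q^d}{m!}\langle a,b,c,\tau,\dots,\tau\rangle_{0,m+3,d},$$
where $(\ ,\ )$ is the Poincaré pairing and $d$ runs over effective classes. It is commutative, associative and unital, and at $q=\tau=0$ it is the cup product.

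Let $C_a$ be the matrix of $a\star$, and put $C_i=C_{\phi_i}$. Associativity and the symmetry of the invariants give
$$C_{a\star b}=C_aC_b,\qquad \partial_iC_j=\partial_jC_i. \tag{1}$$

A finite-dimensional commutative algebra in characteristic zero is semisimple exactly when its trace form is nondegenerate. So put
$$\Delta=\det\big(\operatorname{tr}(C_iC_j)\big)_{i,j}.$$
*Formal generic semisimplicity*, that is, semisimplicity over the fraction field of the coefficient ring, means that the series $\Delta$ is nonzero. When the product converges, its semisimple locus is $\{\Delta\ne0\}$.

## 3. Convergence

Let $X=G/P$. Let the $\phi_i$ be the Schubert classes, with $\phi_i\in H^{2\ell_i}(X)$, and let $\phi_1,\dots,\phi_r$ be the divisors. Then $D=\phi_1+\dots+\phi_r$ is ample, and $q^d=\prod_a q_a^{\phi_a\cdot d}$. We use three standard facts.

* **Nonnegativity.** The entries of each $C_i$ have nonnegative coefficients. Indeed, Gromov–Witten invariants of Schubert classes count maps meeting general translates of Schubert varieties [FP, Lemma 14], and Poincaré duality permutes the Schubert basis.
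* **Ampleness.** The coefficient of $\phi_i$ in the cup power $D^{\ell_i}$ is at least $1$, since it is the $D$-degree of the dual Schubert variety.
* **Divisor equation.** For $a\le r$, each $C_i$ depends on $q_a$ and $\tau_a$ only through $q_ae^{\tau_a}$. In particular, $\partial_aC_i=q_a\,\partial C_i/\partial q_a$.

Write $f\ll g$ if all coefficients of $g-f$ are nonnegative, entrywise in the case of matrices. This relation is preserved by differentiation and by multiplication by series with nonnegative coefficients.

As in Kontsevich–Manin reconstruction [KM], we trade arbitrary insertions for divisors. Divisors need not generate $H^*(X)$. However, their products *dominate* every Schubert class, and this is enough for Cauchy's method of majorants.

**Proof of Theorem A.**

*Step 1: domination.* Write $D^{\star\ell_i}=\sum_j c_j\phi_j$. The first two facts give $c_j\gg0$ for all $j$, and $c_i\gg1$. Hence
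$$C_i\ll\sum_jc_jC_j=C_D^{\ell_i}. \tag{2}$$

*Step 2: a scalar inequality.* Set every $q_a$ equal to $x$ and every $\tau_i$ equal to $t$, and denote this substitution by a bar. Put $\theta=x\,\partial/\partial x$. By (1), the divisor equation and (2),
$$\partial_t\overline{C_D}=\sum_i\overline{\partial_iC_D}=\sum_i\sum_{a\le r}\overline{\partial_aC_i}=\theta\sum_i\overline{C_i}\ \ll\ \theta\sum_i\overline{C_D}^{\,\ell_i}.$$
Let $u=\sum_m u_m(x)t^m$ be the sum of the entries of $\overline{C_D}$. For $k\ge1$, the sum of the entries of $\overline{C_D}^{\,k}$ is $\ll u^k$. The term with $\ell_i=0$ is killed by $\theta$. Therefore
$$\partial_tu\ll\theta\big(p(u)\big)=p'(u)\,\theta u. \tag{3}$$

*Step 3: iteration.* The polynomials $p_m(w)=\int_0^w p'(v)^m\,dv$ have nonnegative coefficients, and $p_0(w)=w$. By (3),
$$\partial_t\,p_m(u)=p'(u)^m\,\partial_tu\ll p'(u)^{m+1}\,\theta u=\theta\,p_{m+1}(u).$$
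By induction, $\partial_t^mu\ll\theta^mp_m(u)$. Now set $t=0$. The operator $\theta^m/m!$ multiplies $x^k$ by $k^m/m!\le e^k$, so
$$u_m(x)\ll p_m\big(u_0(ex)\big).$$
With $b=u_0(e\rho)$, this gives
$$u_m(\rho)\le p_m(b)\le b\,p'(b)^m.$$
Thus $u(\rho,t)<\infty$ for $0\le t<1/p'(b)$. By nonnegativity, $C_D$ converges absolutely on the stated domain. By (2), so does every $C_i$. ∎

In [LLYZ], convergence is phrased in the variables $(q_1e^{\tau_1},\dots,q_re^{\tau_r},\tau_{r+1},\dots,\tau_N)$. By the divisor equation, this is the case $\tau_1=\dots=\tau_r=0$ of Theorem A. The positive-degree potential converges too, since its $q^d$-term is that of $(D\star D,D)$ divided by $(D\cdot d)^3\ge1$.

## 4. Semisimplicity

When the fixed points are isolated, equivariant quantum cohomology is generically semisimple for a classical reason, well known from Givental's work [Gi]. We show that its characters stay distinct when the equivariant parameter is set to zero.

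### 4.1. The equivariant algebra

Let a torus $T$ act on a smooth projective variety $X$ with finitely many fixed points. Theorem B needs only $T=\mathbb C^*$; larger tori are used in §5.

By [BB], $X$ is paved by affine spaces, so its integral homology is even and torsion-free. In particular the Novikov ring $\mathbb C[[q]]$ is a domain. Let $\kappa$ be an algebraic closure of its fraction field, and put $R=\kappa[[\tau]]$.

Lift the $\phi_i$ to a basis of $H_T^*(X)$ over $H_T^*(\mathrm{pt})=\mathbb C[\lambda]$. From now on, $C_i$ and $\Delta$ refer to the *equivariant* big quantum product. They are defined over $\mathbb C[\lambda][[q,\tau]]\subset R[[\lambda]]$, and (1) still holds. We obtain an algebra
$$\mathcal A=\bigoplus_iR[[\lambda]]\,\phi_i,$$
whose reduction at $\lambda=0$ is the non-equivariant big quantum cohomology over $R$.

The localization theorem [AB] gives a ring isomorphism $H_T^*(X)\otimes_{\mathbb C[\lambda]}\mathbb C(\lambda)\cong\mathbb C(\lambda)^N$. So $\Delta|_{q=\tau=0}\neq0$, and hence $\Delta\ne0$. We must show that $\Delta|_{\lambda=0}\ne0$.

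### 4.2. Shift operators

Shift operators are the equivariant form of Seidel's invertible elements [Se]. They were introduced by Okounkov–Pandharipande, Braverman–Maulik–Okounkov and Maulik–Okounkov; see [MO, §8]. We use the version for big quantum cohomology published in [I17].

**Fact** ([I17, Definition 3.9, Remarks 3.10–3.11, Corollaries 3.15–3.16]). *Let a torus $T$ act on a smooth projective variety. For each cocharacter $k$ of $T$ there is a matrix $A_k$ over $\mathbb C[\lambda,z][[q,\tau]]$ such that the operator*
$$\mathbb S_k:\ v(\lambda)\longmapsto A_k\,v(\lambda-kz)$$
*commutes with every $z\partial_i+C_i$. Moreover, $\mathbb S_k\mathbb S_{-k}=q^{d}\cdot\mathrm{id}$ for some class $d$.*

The matrix $A_k$ counts sections of the $X$-bundle over $\mathbb P^1$ with clutching function $k$. Its coefficients are polynomial in $\lambda$ and $z$ because the moduli spaces are compact. To match the statement with [I17], note that every cocharacter is "semi-negative" when $X$ is projective (Remark 3.4 there), and that $\mathbb S_0=\mathrm{id}$ by Theorem 3.14 there.

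Fix $k$, and write $\partial_\lambda$ for the derivative in $\lambda$ in the direction $k$. Let $L\supset R[[\lambda]]$ be an algebraically closed field, equipped with extensions of the derivations $\partial_i$ and $\partial_\lambda$. Since $\Delta\neq0$, we have $\mathcal A\otimes L\cong L^N$. So there are exactly $N$ *characters*, meaning $R[[\lambda]]$-algebra homomorphisms $\chi:\mathcal A\to L$.

**Lemma.** *There is a unit $s\in\mathcal A$ such that, for every character $\chi$ and every $i$,*
$$\partial_\lambda\,\chi(\phi_i)=-\frac{\partial_i\,\chi(s)}{\chi(s)}. \tag{4}$$

*Proof.* The commutation relation in the Fact reads
$$z\,\partial_iA_k+C_i(\lambda)A_k=A_k\,C_i(\lambda-kz).$$
Write $A_k=S+zB+O(z^2)$. The coefficients of $z^0$ and $z^1$ give
$$[C_i,S]=0,\qquad S\,\partial_\lambda C_i+\partial_iS=[B,C_i]. \tag{5}$$
By the first equation, $S$ is $\mathcal A$-linear, so $S=C_s$ with $s=S(1)$. This is the Seidel element. Setting $z=0$ in $\mathbb S_k\mathbb S_{-k}=q^d$ shows that $S$ is invertible over $R[[\lambda]]$, since $q^d\in\kappa^\times$. So $s$ is a unit.

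Regard $\chi$ as a row vector, and the corresponding idempotent $\varepsilon\in\mathcal A\otimes L$ as a column vector. For $a\in\mathcal A$ we have
$$\chi C_a=\chi(a)\chi,\qquad C_a\varepsilon=\chi(a)\varepsilon,\qquad\chi\varepsilon=1.$$
Apply any derivation $\partial$ of $L$ to the middle equation, and multiply on the left by $\chi$. The terms containing $\partial\varepsilon$ cancel, leaving the usual formula for the derivative of an eigenvalue:
$$\chi\,(\partial C_a)\,\varepsilon=\partial\,\chi(a). \tag{6}$$
Also $\chi[B,C_i]\varepsilon=0$. So multiplying the second equation of (5) by $\chi$ on the left and $\varepsilon$ on the right gives
$$\chi(s)\,\partial_\lambda\chi(\phi_i)+\partial_i\chi(s)=0.\qquad ∎$$

Identity (4) is a form of the known principle that Seidel elements make the spectrum of equivariant quantum cohomology Lagrangian; compare [Te, GMP]. The new point is the following use of it.

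### 4.3. Proof of Theorem B

Take $T=\mathbb C^*$ and $k=\mathrm{id}$. Let $K$ be an algebraic closure of $\operatorname{Frac}R$, and let
$$L=\bigcup_{n\ge1}K((\lambda^{1/n}))$$
be the field of Puiseux series, which is algebraically closed. Extend each $\partial_i$ to $K$, and then coefficientwise to $L$. Let $\partial_\lambda$ act termwise. Write $\operatorname{ord}$ for the order in $\lambda$. Then:

* $\partial_i$ never lowers the order;
* $\partial_\lambda$ lowers any finite nonzero order by exactly $1$.

The values of a character are eigenvalues of matrices over $K[[\lambda]]$, so they have order $\ge0$. Since $s$ is a unit, $\operatorname{ord}\chi(s)=0$.

Suppose that two distinct characters $\chi,\chi'$ agree at $\lambda=0$. Put
$$f_i=\chi(\phi_i)-\chi'(\phi_i),\qquad c=\min_i\operatorname{ord}f_i,$$
so that $0<c<\infty$. Since $s$ is an $R[[\lambda]]$-linear combination of the $\phi_i$, we have $\operatorname{ord}(\chi(s)-\chi'(s))\ge c$. Hence
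$$g:=\chi(s)/\chi'(s)=1+O(\lambda^c).$$
Subtracting the identities (4) for $\chi$ and $\chi'$ gives
$$\partial_\lambda f_i=-\frac{\partial_ig}{g}=O(\lambda^c)\qquad\text{for all }i.$$
But for an index $i$ with $\operatorname{ord}f_i=c$, the left side has order $c-1$. This is a contradiction.

So the $N$ characters remain distinct at $\lambda=0$. The $N$-dimensional $K$-algebra $(\mathcal A/\lambda\mathcal A)\otimes_RK$ therefore has $N$ distinct homomorphisms to $K$. By the Chinese remainder theorem it is $K^N$. Thus $\Delta|_{\lambda=0}\neq0$. ∎

The argument differentiates in all $N$ directions $\tau_i$. This is why it does not apply to small quantum cohomology, which can fail to be semisimple for $G/P$.

### 4.4. Proof of the Main Theorem

Convergence is Theorem A. A regular cocharacter of a maximal torus of $G$ acts on $G/P$ with finitely many fixed points, so Theorem B gives formal generic semisimplicity. The non-equivariant discriminant is therefore a nonzero power series that converges on a polydisc about the large-radius limit. Its nonvanishing locus, which is the semisimple locus, is open and dense in that polydisc. ∎

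## 5. Complement: regularity

This section is not needed for the Main Theorem. It shows that the Lemma also yields the regularity conjectured by Perrin and Smirnov and proved in [LLYZ, Theorem 1.4].

**Theorem C.** *The big quantum cohomology of $X=G/P$ over $\mathbb C(q)[[\tau]]$ is a regular ring.*

*Proof.* The extension $\mathbb C(q)[[\tau]]\subset R$ is faithfully flat, and regularity descends along faithfully flat maps of Noetherian rings [Ma, Theorems 23.1 and 23.7]. So we may work over $R$.

Let $T\subset G$ be a maximal torus of rank $n$, with Weyl group $W$. Let $\lambda_1,\dots,\lambda_n$ be coordinates dual to a basis of cocharacters. By the theorems of Borel and Chevalley,
$$H_G^*(\mathrm{pt})=\mathbb C[\lambda]^W=\mathbb C[y_1,\dots,y_n],\qquad H_G^*(X)=H_P^*(\mathrm{pt})=\mathbb C[\xi_1,\dots,\xi_n]$$
are polynomial rings on homogeneous generators, and the second is free over the first.

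Choose the $\phi_i$ to be a homogeneous $\mathbb C[y]$-basis of $H_G^*(X)$. It is also a $\mathbb C[\lambda]$-basis of $H_T^*(X)$. The Gromov–Witten invariants of these classes are $G$-equivariant integrals, so they lie in $\mathbb C[y]$. Hence
$$\mathcal A_G=\bigoplus_iR[[y]]\,\phi_i$$
is a subring of $\mathcal A$. We must show that $\mathcal A_G/(y)$ is regular.

*Step 1: there are $\kappa$-linear derivations $V_1,\dots,V_n$ of $\mathcal A_G$ with $V_j(y_l)=\delta_{jl}$.*

Put $F=\operatorname{Frac}R[[\lambda]]$. Since $\Delta\ne0$, the algebra $E=\mathcal A\otimes F$ is étale over $F$. So every derivation of $F$ extends uniquely to a derivation of the ring $E$, and this extension commutes with the characters. In this step, derivatives mean these extensions, so $\partial_i\phi_l$ need not vanish.

Let $s_1,\dots,s_n$ be the units given by the Lemma for the basis of cocharacters, and let $d_\lambda$ be the differential in the $\lambda$-directions. Characters separate the elements of $E$, so (1), (6) and (4) give
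$$\partial_i\phi_l=\partial_l\phi_i,\qquad d_\lambda\phi_i=-\sum_js_j^{-1}(\partial_is_j)\,d\lambda_j. \tag{7}$$

The ring $\mathcal A$ is finite over $\kappa[[\tau,\lambda]]$, so it is a product of complete local rings with residue field $\kappa$. In each factor, divide $s_j$ by its residue and apply the logarithm series. This defines $\log s_j\in\mathcal A$ with $\partial_i\log s_j=s_j^{-1}\partial_is_j$. To justify termwise differentiation, choose a nonzero $h\in R[[\lambda]]$ clearing the denominators of all $\partial_i\phi_l$. Then $h\partial_i$ is a $\kappa$-linear derivation of $\mathcal A$, so it kills idempotents and is adically continuous.

Thus
$$d_\lambda\phi_i=\partial_i\omega,\qquad\text{where }\ \omega=-\sum_j\log s_j\,d\lambda_j.$$
The group $W$ acts on $\mathcal A$ and $E$ by ring automorphisms through $\lambda$, fixing $R$ and the $\phi_i$. By uniqueness of the extended derivations, this action commutes with $\partial_i$ and $d_\lambda$. So we may replace $\omega$ by its $W$-average.

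By Solomon's theorem [So], every $W$-invariant polynomial $1$-form is a $\mathbb C[y]$-linear combination of the $dy_j$. Applying this degree by degree, we get
$$\omega=\sum_{j,l}v_{jl}\,\phi_l\,dy_j,\qquad v_{jl}\in R[[y]].$$
The $dy_j$ form an $F$-basis of $\bigoplus_j F\,d\lambda_j$. The dual derivations $\partial/\partial y_j$ therefore satisfy $\partial\phi_i/\partial y_j=\partial_i\big(\sum_lv_{jl}\phi_l\big)$. Define
$$V_j=\frac{\partial}{\partial y_j}-\sum_lv_{jl}\,\partial_l.$$
This derivation preserves $R[[y]]$, and $V_j(y_l)=\delta_{jl}$. By the first equation of (7),
$$V_j\phi_i=\sum_l(\partial_iv_{jl})\,\phi_l\in\mathcal A_G.$$
So $V_j$ preserves $\mathcal A_G$.

*Step 2: every maximal ideal $\mathfrak m$ of $\mathcal A_G$ is generated by $N+n$ elements.*

Since $\mathcal A_G$ is finite over $\kappa[[\tau,y]]$, the ideal $\mathfrak m$ contains all $\tau_i$ and $y_j$, and its residue field is $\kappa$. Let $a_j\in\kappa$ be the residue of $\xi_j$, and put
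$$I=(\tau_1,\dots,\tau_N,\ \xi_1-a_1,\dots,\xi_n-a_n)\subset\mathfrak m.$$
The small $G$-equivariant quantum ring is graded with $\deg q_a>0$, and it reduces to $\mathbb C[\xi]$ modulo $q$. By induction on degree, the $\xi_j$ generate it as a $\mathbb C[q]$-algebra. Hence each $\phi_i$ and each $y_j$ is congruent modulo $I$ to a constant in $\kappa$. For $y_j$ this constant is zero, because $y_j\in\mathfrak m$. It follows that $\mathcal A_G/I=\kappa$, so $I=\mathfrak m$.

*Step 3: conclusion.* The $V_j$ induce linear forms on $\mathfrak m/\mathfrak m^2$, which show that $y_1,\dots,y_n$ are linearly independent there. By Step 2, the cotangent space of $\mathcal A_G/(y)$ at $\mathfrak m$ has dimension at most $N$. Each local factor of $\mathcal A_G/(y)$ is finite and free over $R$, so it has Krull dimension $N$. It is therefore regular. ∎

## References

[AB] M. Atiyah, R. Bott, *The moment map and equivariant cohomology*, Topology 23 (1984).

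[BB] A. Białynicki-Birula, *Some theorems on actions of algebraic groups*, Ann. of Math. 98 (1973).

[Ch] C. H. Chow, *The D-module mirror conjecture for flag varieties*, arXiv:2311.15523.

[FP] W. Fulton, R. Pandharipande, *Notes on stable maps and quantum cohomology*, Proc. Sympos. Pure Math. 62, Part 2 (1997).

[Gi] A. Givental, *Semisimple Frobenius structures at higher genus*, Int. Math. Res. Not. (2001).

[GMP] E. González, C. Y. Mak, D. Pomerleano, *Affine nil-Hecke algebras and quantum cohomology*, arXiv:2202.05785.

[HLYZZ] T. Hinault, C. Li, T. Y. Yu, C. Zhang, S. Zhang, *Unfolding of equivariant F-bundles and application to the mirror symmetry of flag varieties*, arXiv:2505.09950.

[I07] H. Iritani, *Convergence of quantum cohomology by quantum Lefschetz*, J. Reine Angew. Math. 610 (2007).

[I17] H. Iritani, *Shift operators and toric mirror theorem*, Geom. Topol. 21 (2017); arXiv:1411.6840.

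[I26] H. Iritani, *Convergence of Gromov–Witten potentials by localization*, arXiv:2611.41362.

[KM] M. Kontsevich, Yu. Manin, *Gromov–Witten classes, quantum cohomology, and enumerative geometry*, Comm. Math. Phys. 164 (1994).

[LLYZ] C. Li, Z. Liu, T. Y. Yu, C. Zhang, *Convergence and semisimplicity of big quantum cohomology of flag varieties*, arXiv:2610.28418.

[Ma] H. Matsumura, *Commutative Ring Theory*, Cambridge University Press, 1986.

[Mi] T. Milanov, *Convergence of the big J-function of a GKM manifold*, arXiv:2611.23650.

[MO] D. Maulik, A. Okounkov, *Quantum groups and quantum cohomology*, Astérisque 408 (2019).

[Ri] K. Rietsch, *A mirror symmetric construction of $qH_T^*(G/P)_{(q)}$*, Adv. Math. 217 (2008).

[Se] P. Seidel, *$\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings*, Geom. Funct. Anal. 7 (1997).

[So] L. Solomon, *Invariants of finite reflection groups*, Nagoya Math. J. 22 (1963).

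[Te] C. Teleman, *Gauge theory and mirror symmetry*, Proceedings of the ICM, Seoul, 2014.
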